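\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hd}{\mathcal{H}^d}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

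\begin{document}
\title{On polyharmonic maps in supercritical dimensions:\\ The energy identity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study weakly convergent sequences of extrinsic $m$-polyharmonic maps from a domain of $\R^N$ into an arbitrary closed manifold, for all $m\ge2$ and $N>2m$. The maps are smooth or, if $m=2$, merely stationary. We prove that the defect measure is $(N-2m)$-rectifiable and that its density is almost everywhere a finite sum of energies of bubbles.
\end{abstract}

\noindent\textbf{Mathematics Subject Classification 2020}: 58E20, 35J48, 35B44, 28A75.

\section{Introduction}\label{section:1}

We are concerned with sequences of solutions to the extrinsic polyharmonic map equation
\begin{equation}\label{eq:map}
(-\Delta)^mu\perp T_u\M\qquad\text{in}\quad\Omega\subset\R^N.
\end{equation}
Here $\Omega$ is open, $\M\subset\R^K$ is a smooth compact submanifold without boundary, and our standing assumption is
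\begin{equation}\label{eq:ass}
m\ge2,\qquad d:=N-2m\ge1.
\end{equation}
Equation \eqref{eq:map} is the Euler--Lagrange equation of $E(u):=\int|D^mu|^2\,dx$, where $D^mu$ is the full tensor of derivatives of order $m$. This energy is dilation invariant on $\R^{2m}$, and a sequence of solutions may lose energy along a $d$-dimensional set. The \emph{energy identity} is the assertion that the lost energy is exactly that of finitely many entire solutions on the normal spaces of this set. In other words, nothing is lost in the \emph{necks} between the scales at which these solutions appear.

For harmonic maps ($m=1$) from surfaces, the identity was proved by Jost \cite{Jo}, Ding and Tian \cite{DT} and Parker \cite{Pa}. For $N>2$, Lin \cite{Li} showed that the defect measure of a sequence of stationary harmonic maps is rectifiable. Lin and Rivi\`ere \cite{LiR} obtained the identity when the target is a sphere, and the case of general targets was settled two decades later by Naber and Valtorta \cite{NV}.

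For $m\ge2$, the critical dimension $N=2m$ is well understood. Weak solutions are smooth by Gastel and Scheven \cite{GS}. The energy identity is due to Wang and Zheng \cite{WZ} and Laurain and Rivi\`ere \cite{LaR} for $m=2$, and to Ai and Yin \cite{AY} for all $m$.

Much less is available when $N>2m$. For stationary biharmonic maps there is a monotonicity formula (Chang, Wang and Yang \cite{CWY}, Angelsberg \cite{An}) and a small energy regularity theorem (\cite{CWY}, Wang \cite{Wa}, Struwe \cite{St}), and Scheven \cite{Sc} studied their defect measures. We also recall an announcement by Guo, Wang and Xiang of the energy identity for $m=2$ and round spheres, along the lines of \cite{LiR}. We could not verify this reference, and we claim no priority for that case. For $m\ge3$ the lack of a monotonicity formula is a further obstacle, as is pointed out in \cite{AY}. Blatt \cite{Bl} found one for $m=3$ and $6<N\le20$, and Gastel \cite{Ga} treated minimizers under a topological condition on $\M$. To our knowledge, the energy identity for general targets has been open for every pair $(m,N)$ in \eqref{eq:ass}. Our aim is to prove it for all of them.

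We begin with the notions of solution and of bubble. Let $\Pi(q)$ be the orthogonal projection of $\R^K$ onto $T_q\M$.

\begin{definition}\label{def:sol}
A map $u\in H^m_\loc(\Omega;\M)$ is \emph{weakly polyharmonic} if
\[
\int_\Omega D^mu\cdot D^m(\Pi(u)\varphi)\,dx=0\quad\text{for all }\varphi\in C_c^\infty(\Omega;\R^K).
\]
A function $u\in H^m_\loc(\Omega;\R^K)$ is \emph{stationary} if the first variation of $E$ along $u\circ(\mathrm{id}+tX)$ vanishes at $t=0$ for all $X\in C_c^\infty(\Omega;\R^N)$.
\end{definition}

\begin{definition}\label{def:bubble}
Let $u_k\in H^m_\loc(\Omega;\R^K)$ and $x\in\Omega$. A \emph{rescaling of $(u_k)$ at $x$} is a sequence $u_{k_j}(x_j+r_j\,\cdot)-c_j$ with $k_j\to\infty$, $x_j\to x$, $r_j\to0$ and $c_j\in\R^K$. A \emph{bubble at $x$} is a nonconstant $\omega\in H^m_\loc(\R^{2m};\R^K)$ with
\[
E(\omega)=\int_{\R^{2m}}|D^m\omega|^2\,dz<\infty,\qquad \sup_{R\ge1}R^{2-2m}\int_{|z|<R}|\nabla\omega|^2\,dz<\infty,
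\]
such that, in suitable orthonormal coordinates $(y,z)\in\R^d\times\R^{2m}$, some rescaling at $x$ converges to $\omega(z)$ in $C^\infty_\loc$ away from finitely many planes $\R^d\times\{z_i\}$. If the $u_k$ take values in $\M$, we take $c_j=0$.
\end{definition}

Our main result reads as follows.

\begin{theorem}\label{thm:main}
Suppose \eqref{eq:ass}. Let $u_k:\Omega\to\M$ be weakly polyharmonic maps such that either every $u_k$ is smooth, or $m=2$ and every $u_k$ is stationary. Assume that
\[
u_k\rightharpoonup u\ \text{ in }H^m_\loc(\Omega),\qquad |D^mu_k|^2dx\rightharpoonup|D^mu|^2dx+\nu\ \text{ as Radon measures}.
\]
Then there is a relatively closed set $\Sigma\subset\Omega$ with the following properties.
\begin{itemize}
\item[\rm(i)] $\Sigma$ has locally finite $\Hd$-measure and $u_k\to u$ in $C^\infty_\loc(\Omega\setminus\Sigma)$.
\item[\rm(ii)] $\Sigma$ is countably $d$-rectifiable and $\nu=\Theta\,\Hd\res\Sigma$ for a positive function $\Theta$.
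\item[\rm(iii)] For $\Hd$-a.e.\ $x\in\Sigma$ there are finitely many bubbles $\omega_1,\dots,\omega_q$ at $x$ such that
\[
\Theta(x)=\sum_{i=1}^q\int_{\R^{2m}}|D^m\omega_i|^2\,dz.
\]
Each $\omega_i$ is a smooth polyharmonic map from $\R^{2m}$ to $\M$, and $E(\omega_i)\ge\e_1$ for a constant $\e_1=\e_1(m,N,\M)>0$.
\end{itemize}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Every sequence with bounded energy has a subsequence which converges as in Theorem \ref{thm:main}. If $\M$ carries no nonconstant smooth polyharmonic map from $\R^{2m}$ with finite energy, then the convergence is strong in $H^m_\loc$.
\item One may replace $|D^mu|^2$ by $|\Delta^{m/2}u|^2$ or $|\nabla\Delta^{(m-1)/2}u|^2$. The difference is the divergence of a bilinear expression in $D^{m-1}u$ and $D^mu$, so Definition \ref{def:sol} and the measure $\nu$ do not change.
\item For $m\ge3$ we do not treat singular stationary maps. Smoothness is used only through Proposition \ref{prop:eps}.
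\end{enumerate}
\end{remark}

The plan of the proof resembles that of the Liouville theorem of Hasegawa, Ikoma and Kawakami \cite{HIK} for the fractional Hardy--H\'enon equation, which builds on \cite{DDW,FF}. There a local Pohozaev identity for weak solutions yields a monotonicity formula, rescaling produces a homogeneous solution, and a comparison of explicit constants shows that this solution vanishes. In our problem the local Pohozaev identity expresses the energy lost in a neck as a sum over scales. If this sum is not small, rescaling produces the profile $\sigma\log|z|$, whose gradient is homogeneous. We have no stability assumption, and we exclude the profile by a second use of the Pohozaev identity and the sign of an explicit constant (Lemmata \ref{lem:log} and \ref{lem:liouville}).

Several ideas are borrowed. The analysis of defect measures follows \cite{Li}. From \cite{NV} we take the use of neck regions, and the insight that the Pohozaev identity has to be centered on a best approximation of the concentration set. The estimate of tilt by height and the harmonic blow-up of the height come from Allard \cite{Al}, and the stopping time construction is of the type used by David and Semmes \cite{DS}. Two points differ from these works. First, instead of constructing an approximating submanifold, we select one cube of the neck which dominates all the others in a weighted sense and blow up there. This needs only the leading term of the Pohozaev identity, so the sign of the other terms is irrelevant. Second, for $m\ge3$ we do not take a small energy estimate as an input. We deduce it from an abstract version of the energy identity, applied to a minimal counterexample.

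Section \ref{section:2} contains the Pohozaev identity, an abstract class of functions, and the rectifiability of defect measures in that class. Necks are studied in section \ref{section:3}. In section \ref{section:4} we prove the energy identity in the abstract class, show that the maps of Theorem \ref{thm:main} belong to it, and conclude.

\section{Preliminaries}\label{section:2}

We first fix some notation. If $B=B_r(x)$, then $\lambda B:=B_{\lambda r}(x)$. A \emph{plane} is a $d$-dimensional affine subspace $L\subset\R^N$, and $P_L$ is the orthogonal projection onto its direction. Orthonormal coordinates $(y,z)\in\R^d\times\R^{2m}$ are \emph{adapted to $L$} if $L=\{z=0\}$. The volume of the unit ball of $\R^d$ is $\alpha_d$. For $u\in H^m_\loc$ we put
\[
A_{ij}:=\partial_iD^{m-1}u\cdot\partial_jD^{m-1}u,\qquad g_l:=|D^mu|\,|D^{m-l}u|\quad(1\le l\le m-1).
\]
The matrix $A$ is symmetric and nonnegative, with trace $|D^mu|^2$. For a ball $B$ of radius $r$, set
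\[
\Phi(B):=r^{-d}\int_B|D^mu|^2dx,\qquad \Lambda(B):=\sum_{j=1}^{m-1}r^{2j-N}\int_B|D^ju|^2dx,\qquad \E:=\Phi+\Lambda.
\]
These quantities are invariant under rescaling. We write $\E(u;B)$ etc.\ when the function has to be specified. Subtracting from $u$ the polynomial of degree at most $m-1$ given by the Poincar\'e inequality, we get
\begin{equation}\label{eq:camp}
\Lambda(\theta B)\le C\theta^2\Lambda(B)+C_\theta\Phi(B)\qquad(0<\theta<1).
\end{equation}
Iterating \eqref{eq:camp} with a small fixed $\theta$ gives
\begin{equation}\label{eq:camp2}
\limsup_{r\to0}\Lambda(B_r(x))\le C\limsup_{r\to0}\Phi(B_r(x)).
\end{equation}

\subsection{The Pohozaev identity and a monotonicity formula}\label{section:2.1}

For a smooth vector field $X$, the Leibniz rule shows that
\begin{equation}\label{eq:p}
\begin{aligned}
\p(u,X)&:=2D^mu\cdot\big\{D^m(X\cdot\nabla u)-X\cdot\nabla D^mu\big\}-|D^mu|^2\diver X\\
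&\phantom{:}=2m\,A:DX-|D^mu|^2\diver X+\cR(u,X),
\end{aligned}
\end{equation}
where $\cR$ is a sum of contractions of $\sum_iD^{l+1}X^i\otimes D^{m-l-1}\partial_iu\otimes D^mu$ with $1\le l\le m-1$. In particular $\p(u,X)$ makes sense for $u\in H^m_\loc$, and
\[
|\cR(u,X)|\le C\sum_{l=1}^{m-1}|D^{l+1}X|\,g_l.
\]
By a change of variables, $u$ is stationary if and only if it satisfies the local Pohozaev identity
\begin{equation}\label{eq:poh}
\int_\Omega\p(u,X)\,dx=0\quad\text{for all }X\in C_c^\infty(\Omega;\R^N).
\end{equation}
Where $u$ is smooth, we have
\begin{equation}\label{eq:psmooth}
\p(u,X)=2D^mu\cdot D^m(X\cdot\nabla u)-\diver(|D^mu|^2X).
\end{equation}
Hence smooth solutions of \eqref{eq:map} are stationary.

Let $(u_k)$ be stationary, with $\nabla u_k$ bounded in $H^{m-1}_\loc$. After subtracting constants and passing to a subsequence,
\[
u_k\rightharpoonup u\ \text{ in }H^m_\loc,\qquad \mu_k:=|D^mu_k|^2dx\rightharpoonup\mu,\qquad A(u_k)\,dx\rightharpoonup\bA,
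\]
where $\bA$ is a nonnegative matrix-valued measure with trace $\mu$. We call $(u,\mu,\bA)$ the \emph{limit} of the sequence, and $\nu:=\mu-|D^mu|^2dx\ge0$ its \emph{defect measure}. Since $u_k\to u$ strongly in $H^{m-1}_\loc$, \eqref{eq:poh} passes to the limit:
\begin{equation}\label{eq:pohlim}
2m\int DX:d\bA-\int\diver X\,d\mu+\int\cR(u,X)\,dx=0.
\end{equation}
A single stationary function is the limit of a constant sequence, so the next two lemmata apply to it as well.

Fix a smooth nonincreasing function $\phi$ with $\phi=1$ on $[0,1/2]$ and $\phi=0$ on $[1,\infty)$, and put
\[
\Psi(x,r):=r^{-d}\int\phi\Big(\frac{|x'-x|}{r}\Big)d\mu(x'),\qquad c_\phi:=\int_{\R^d}\phi(|y|)\,dy\le\alpha_d.
\]

\begin{lemma}\label{lem:mono}
Let $B_r(x)\Subset\Omega$ and write $\xi=x'-x$. Then
\[
\bigg|r\,\partial_r\Psi(x,r)-\frac{2m}{r^{d+1}}\int\Big|\phi'\Big(\frac{|\xi|}{r}\Big)\Big|\frac{\xi\otimes\xi}{|\xi|}:d\bA(x')\bigg|\le C\sum_{l=1}^{m-1}r^{-d-l}\int_{B_r(x)\setminus B_{r/2}(x)}g_l\,dx'.
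\]
\end{lemma}

\begin{proof}
Take $X=\phi(|\xi|/r)\xi$ in \eqref{eq:pohlim}. The first two terms add up to
\[
-d\int\phi\,d\mu-\int\frac{|\xi|}{r}\phi'\,d\mu+\frac{2m}{r}\int\phi'\,\frac{\xi\otimes\xi}{|\xi|}:d\bA,
\]
and the two integrals against $\mu$ equal $r^{d+1}\partial_r\Psi$. The field $X$ is affine in $B_{r/2}(x)$ and $|D^{l+1}X|\le Cr^{-l}$, which bounds the third term.
\end{proof}

\begin{lemma}\label{lem:plane}
Let $L$ be a plane with adapted coordinates $(y,z)$.
\begin{itemize}
\item[\rm(i)] If $0\le\zeta\le1$, $|\nabla\zeta|\le C/r$ and $|\nabla_z\zeta|\le C|z|/r^2$, then pointwise
\[
\p(u,\zeta^2z)\le-m\zeta^2A:P_L+Cr^{-2}|z|^2|D^mu|^2+|\cR(u,\zeta^2z)|.
\]
\item[\rm(ii)] Let $(u,\mu,\bA)$ be a limit on $\R^N$ with $\nabla_yu=0$ and $\bA:P_L=0$. Then $\mu$ is invariant under translations in $y$.
\item[\rm(iii)] Let $(u,\mu,\bA)$ be a limit on $\R^N$ with $u$ constant and $\supp\mu\subset L$. Then $\bA:P_L=0$ and $\mu=\theta\,\Hd\res L$ for a constant $\theta\ge0$.
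\end{itemize}
\end{lemma}

\begin{proof}
For $X=\zeta^2z$ we have
\begin{equation}\label{eq:cacc}
2m\,A:DX-(\operatorname{tr}A)\diver X=-2m\zeta^2A:P_L+4m\zeta\,Az\cdot\nabla\zeta-2\zeta(\operatorname{tr}A)\,z\cdot\nabla_z\zeta.
\end{equation}
Since $|Az\cdot\nabla_y\zeta|\le|z||\nabla\zeta|(\operatorname{tr}A)^{1/2}(A:P_L)^{1/2}$, Young's inequality gives (i).

In (ii), let $e$ be parallel to $L$. Then $\bA e=0$ because $\bA\ge0$, and $\cR(u,\varphi e)=0$ for every test function $\varphi$. Thus \eqref{eq:pohlim} with $X=\varphi e$ reads $\int\partial_e\varphi\,d\mu=0$.

In (iii), $z=0$ on $\supp\mu$, so \eqref{eq:pohlim} and \eqref{eq:cacc} give $\bA:P_L=0$. Now (ii) applies.
\end{proof}

The sign in the following computation is what finally rules out energy in necks.

\begin{lemma}\label{lem:log}
Let $\ell(z):=\log|z|$ on $\R^{2m}$ and $\gamma:=\int_{|z|=1}|D^m\ell|^2\,dS>0$. If $\chi\in C_c^\infty(\R^{2m})$ equals $1$ for $|z|\le1$, then
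\[
\int_{|z|>\rho}\p(\ell,\chi z)\,dz=-\gamma\qquad\text{for all }\rho\in(0,1).
\]
\end{lemma}

\begin{proof}
It is classical that $(-\Delta)^m\ell=c\,\delta_0$ for some constant $c$. Choose $\ell_\e\in C_c^\infty(\R^{2m})$ which equals $\ell$ for $\e\le|z|\le1$, does not depend on $\e$ for $|z|\ge1$, and satisfies $\ell_\e(0)=\log\e$ and $|D^m\ell_\e|\le C\e^{-m}$ for $|z|\le\e$. Then $c\log\e=\int D^m\ell\cdot D^m\ell_\e\,dz=-\gamma\log\e+O(1)$, so $c=-\gamma$. Since $\chi z\cdot\nabla\ell=\chi$ and $D^m\chi=0$ for $|z|\le\rho$, \eqref{eq:psmooth} gives
\[
\int_{|z|>\rho}\p(\ell,\chi z)\,dz=2\int_{\R^{2m}}D^m\ell\cdot D^m\chi\,dz+\rho\int_{|z|=\rho}|D^m\ell|^2\,dS=-2\gamma+\gamma.\qedhere
\]
\end{proof}

\subsection{Local regularity and the concentration set}\label{section:2.2}

Until subsection \ref{section:4.2} the target plays no role, and we work in the following class.

\begin{definition}\label{def:class}
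Fix positive constants $\e_0,C_0,C_1,\dots$. We denote by $\cA(\Omega)$ the set of stationary $u\in H^m_\loc(\Omega;\R^K)$ with the following property. If $B\subset\Omega$ is a ball of radius $r$ and $\E(B)\le\e_0$, then $u$ is smooth in $\frac34B$ and
\begin{equation}\label{eq:R}
r^j|D^ju|\le C_j\,\E(B)^{1/2}\quad(j\ge1),\qquad r^{2m}|\Delta^mu|\le C_0\,\E(B)\qquad\text{in }\tfrac34B.
\end{equation}
\end{definition}

The class is invariant under rigid motions and dilations of the domain and under addition of constants. From now on, generic constants may depend on $m,N,K$ and on the constants in Definition \ref{def:class}.

\begin{lemma}\label{lem:sigma}
Let $(u,\mu,\bA)$ be the limit of $u_k\in\cA(\Omega)$ and put
\[
\Sigma:=\Big\{x\in\Omega:\ \limsup_{r\to0}r^{-d}\mu(B_r(x))>0\Big\}.
\]
There is $\e_1=\e_1(m,N,\e_0)>0$ such that this upper limit is at least $\alpha_d\e_1$ at every $x\in\Sigma$. Moreover, $\Sigma$ is relatively closed and has locally finite $\Hd$-measure, $u_k\to u$ in $C^\infty_\loc(\Omega\setminus\Sigma)$, and $\supp\nu\subset\Sigma$.
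\end{lemma}

\begin{proof}
Suppose that the upper limit at $x$ is less than $\alpha_d\e_1$. If $\e_1$ is small, then \eqref{eq:camp2} for $u$ and the strong convergence in $H^{m-1}_\loc$ give an $r>0$ with $\E(u_k;B_r(x))\le\e_0$ for all large $k$. By \eqref{eq:R} the convergence is smooth near $x$, so a neighborhood of $x$ meets neither $\Sigma$ nor $\supp\nu$. The bound for $\Hd$ follows from the lower bound for the upper density by the Vitali covering lemma.
\end{proof}

\subsection{Rectifiability of the defect measure}\label{section:2.3}

We use two known results. The first is the Fefferman--Phong inequality (\cite{Fe}, \cite[Theorem 1]{SW}): if $2<p\le N/l$ and $W\ge0$ satisfies $\int_BW^p\,dx\le M^ps^{N-lp}$ for all $s>0$ and all balls $B$ of radius $s$, then
\begin{equation}\label{eq:FP}
\|Wh\|_{L^2(\R^N)}\le CM\|D^lh\|_{L^2(\R^N)}\quad\text{for all }h\in H^l(\R^N).
\end{equation}
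The second is the theorem of Preiss \cite{Pr}: if $\lim_{r\to0}r^{-d}\nu(B_r(x))$ exists in $(0,\infty)$ for $\nu$-a.e.\ $x$, then $\nu=\Theta\,\Hd\res\Sigma'$ with $\Sigma'$ countably $d$-rectifiable.

\begin{proposition}\label{prop:rect}
In the situation of Lemma \ref{lem:sigma}, $\Sigma$ is countably $d$-rectifiable and $\nu=\Theta\,\Hd\res\Sigma$, where $\e_1\le\Theta<\infty$ holds $\Hd$-a.e.\ on $\Sigma$.
\end{proposition}

\begin{proof}
With $g_l$ formed from the limit $u$, put
\[
J(x;a,b):=\sum_{l=1}^{m-1}\int_{a\le|x'-x|\le b}g_l(x')|x'-x|^{-d-l}\,dx'.
\]
Lemma \ref{lem:mono} and $\bA\ge0$ give
\begin{equation}\label{eq:almost}
\Psi(x,r)\le\Psi(x,r')+CJ(x;r/2,r')\qquad(r<r').
\end{equation}
Fix a compact set $F\subset\Sigma$ and $\eta\in C_c^\infty(\Omega)$ equal to $1$ near $F$. Let $r_0$ be so small that $\eta=1$ on the closed $r_0$-neighborhood $U(r_0)$ of $F$. For $M>2\max_F\Psi(\cdot,r_0)+r_0^{-d}\nu(F)$ and $x\in F$, set
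\[
a(x):=\sup\{r\le r_0:\Psi(x,r)>M\}\qquad(\sup\emptyset:=0),
\]
and for $t>0$ and $x'\in\R^N$ set
\[
\psi_t(x'):=t^{-d}\nu(\{x\in F\cap B_t(x'):a(x)\le2t\}).
\]
Then $\psi_t\le4^dM$. This is clear if $4t>r_0$. If $4t\le r_0$ and $x$ belongs to the set in question, it follows from $\nu(B_t(x'))\le(4t)^d\Psi(x,4t)$. By Fubini's theorem and the bound for $\psi_{2s}$, we also have $\int_B\psi_t\,dx'\le CMt^{2m}s^d$ for each ball $B$ of radius $s\ge t$. Therefore
\[
\Big(s^{-N}\int_B\psi_t^p\,dx'\Big)^{1/p}\le CM\min\{1,t/s\}^{2m/p}\qquad\text{for all }s,t>0,\ p\ge1.
\]
For $1\le l\le m-1$ choose $p\in(2,2m/l)$. Summing over $t\in2^{\mathbb Z}$, we see that
\[
W_l(x'):=\int_{\{x\in F:\ a(x)\le2|x'-x|\}}|x'-x|^{-d-l}\,d\nu(x)\le C\sum_{t\in2^{\mathbb Z}}t^{-l}\psi_t(x')
\]
satisfies the hypothesis of \eqref{eq:FP} with $CM$ in place of $M$. Hence
\begin{equation}\label{eq:Jint}
\begin{aligned}
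\int_FJ(x;a(x)/2,r_0)\,d\nu(x)&\le\|D^mu\|_{L^2(U(r_0))}\sum_l\|W_l\,\eta D^{m-l}u\|_{L^2}\\
&\le C'M\|D^mu\|_{L^2(U(r_0))},
\end{aligned}
\end{equation}
where $C'$ depends on $u$ and $\eta$ but not on $r_0$ or $M$.

If $a(x)>0$, then $\Psi(x,a(x))=M$, and \eqref{eq:almost} gives $J(x;a(x)/2,r_0)\ge M/(2C)$. So the set of $x\in F$ at which $\Psi(x,r)$ is unbounded as $r\to0$ has $\nu$-measure at most $2CC'\|D^mu\|_{L^2(U(r_0))}$. Since $F$ is a Lebesgue null set, letting $r_0\to0$ shows that this set is $\nu$-null. Now keep $r_0$ fixed. For $\nu$-a.e.\ $x\in F$ we have $a(x)=0$ once the integer $M$ is large, and thus $J(x;0,r_0)<\infty$ for $\nu$-a.e.\ $x\in F$ by \eqref{eq:Jint}.

At such a point, \eqref{eq:almost} shows that $\Psi(x,r)$ has a finite limit as $r\to0$, for every admissible $\phi$. Letting $\phi$ approach the characteristic function of $[0,1)$, we find that $r^{-d}\mu(B_r(x))$ has a finite limit too. In particular $\nu\ll\Hd$. Since $|D^mu|^2\in L^1_\loc$, we have
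\begin{equation}\label{eq:zero}
\Phi(u;B_r(x))\to0\quad\text{as }r\to0\qquad\text{for $\Hd$-a.e.\ }x.
\end{equation}
So $r^{-d}\nu(B_r(x))$ has a limit in $[\alpha_d\e_1,\infty)$ for $\nu$-a.e.\ $x$, and the theorem of Preiss applies. Finally, by \eqref{eq:zero} and Lemma \ref{lem:sigma}, $\nu$ has positive upper density at $\Hd$-a.e.\ point of $\Sigma$. Thus $\Hd\res\Sigma\ll\nu$, and we may take $\Sigma'=\Sigma$.
\end{proof}

\section{Energy estimates in necks}\label{section:3}

In this section $u\in\cA(B_{50})$ and $\mu=|D^mu|^2dx$. We fix a number $\Phi_0\ge1$, on which constants may depend. For a ball $B$ of radius $r$, define the height
\[
H(B):=\min_L\ r^{-d-2}\int_B\dist(x,L)^2\,d\mu(x),
\]
where $L$ runs over all planes. Given $\delta>0$, a ball $B\subset B_{50}$ is called \emph{good} if
\[
\Phi(B)\le\Phi_0\qquad\text{and}\qquad\Lambda(B)+H(B)\le\delta,
\]
and \emph{bad} otherwise. The scale at which the neck around $x$ ends is
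\[
s_\delta(x):=\sup\{r:\ B_r(x')\text{ is bad for some }x'\text{ with }|x'-x|\le40r\}\qquad(\sup\emptyset:=0).
\]
Our goal is to show that the density hardly changes above this scale.

\begin{proposition}\label{prop:neck}
There are $\delta_0\in(0,1)$ and $C_*>0$ with the following property. Let $\delta\le\delta_0$, and suppose that all balls in $B_{50}$ of radius at least $1/8$ are good. Then there is a Borel set $Z$ with $\mu(Z)\le C_*\delta^{1/4}$ such that every $x\in B_1\setminus Z$ satisfies $s_\delta(x)>0$ and
\[
|\Psi(x,r)-\Psi(x,1)|\le\delta^{1/4}\qquad\text{for }8s_\delta(x)\le r\le1.
\]
\end{proposition}

\subsection{A nonexistence result}\label{section:3.1}

The blow-up in subsection \ref{section:3.3} will lead to the following situation.

\begin{lemma}\label{lem:liouville}
Let $L=\{z=0\}$ and let $v\in C^\infty(\R^N\setminus L;\R^K)$ solve $\Delta^mv=0$. Assume that
\begin{itemize}
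\item[\rm(a)] $\displaystyle\int_{|y|<R,\ \rho<|z|<2\rho}|\nabla v|^2\,dx\le CR^{d+1}\rho^{2m-5/2}$ whenever $\rho>0$ and $R\ge\max\{1,\rho\}$;
\item[\rm(b)] there is a $d$-dimensional subspace $V$ such that $D^{m-1}\partial_ev=0$ for all $e\in V$ on some nonempty open set;
\item[\rm(c)] for some $\zeta\in C_c^\infty(\R^d)\setminus\{0\}$ and some $\chi$ as in Lemma \ref{lem:log},
\[
\liminf_{\rho\to0}\int_{|z|>\rho}\p\big(v,\zeta(y)^2\chi(z)z\big)\,dx\ge0.
\]
\end{itemize}
Then $v$ is constant.
\end{lemma}

\begin{proof}
By (a) and interior estimates, $|\nabla v(x)|=O(|x|^{-3/4})$ at infinity in each cone $\{|z|\ge c|x|\}$ with $c>0$. The function $v$ is analytic on the connected set $\R^N\setminus L$. By (b), $\partial_ev$ is a polynomial for $e\in V$, and the decay forces $\partial_ev=0$.

If $V$ contains a vector $e\notin L$, then almost every line $x+\R e$ misses $L$, and $\nabla v(x)=\lim_{t\to\infty}\nabla v(x+te)=0$. So we may assume that $V=L$, that is, $v=v(z)$. Then (a) with $R=\max\{1,\rho\}$ reads
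\begin{equation}\label{eq:growth}
\rho^{2-2m}\int_{\rho<|z|<2\rho}|\nabla v|^2\,dz\le C\max\{\rho,\rho^{-1}\}^{1/2}.
\end{equation}
For a spherical harmonic $Y$ of degree $i$ in $\R^{2m}$, we have
\[
\Delta^m\big(|z|^aY\big)=\prod_{j=0}^{m-1}\big(a^2-(i+2j)^2\big)\,|z|^{a-2m}Y.
\]
The roots $a=\pm(i+2j)$ are integers, and they are simple except for the double root $a=0$ when $i=0$. Expanding $v$ in spherical harmonics, we see that \eqref{eq:growth} excludes every nonzero root. Hence $v=c+\sigma\log|z|$ with $c,\sigma\in\R^K$.

The integrand in (c) is linear in the vector field, with coefficients independent of $y$. So the terms containing derivatives of $\zeta^2$ integrate to zero, and by Lemma \ref{lem:log} the integral equals $-\gamma|\sigma|^2\int\zeta^2\,dy$ for $\rho<1$. Thus $\sigma=0$.
\end{proof}

\subsection{Decomposition into cubes}\label{section:3.2}

Assume the hypothesis of Proposition \ref{prop:neck}, with $\delta$ small. A ball $B$ is \emph{light} if $\E(B)\le\e_0$, and \emph{heavy} otherwise. A good heavy ball has $\Phi(B)\ge\e_0/2$. For a good light ball $B$ we claim that
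\begin{equation}\label{eq:light}
\E(B')\le C\sqrt\delta<\e_0\qquad\text{for every ball }B'\subset\tfrac9{16}B.
\end{equation}
Indeed, let $r$ be the radius of $B$ and let $L$ realize $H(B)$. We use $|D^mu|\le Cr^{-m}$ on the part of $\frac34B$ where $\dist(\cdot,L)\le\delta^{1/4}r$, and $H(B)\le\delta$ on the rest. This gives $\E(\frac34B)\le C\sqrt\delta$, and \eqref{eq:R} for the ball $\frac34B$ yields \eqref{eq:light}.

Define
\begin{equation}\label{eq:rho}
\varrho(x):=\max\Big\{0,\ \frac{|x|-2}{10},\ \sup_{B_r(x')\text{ bad}}\Big(4r-\frac{|x-x'|}{10}\Big)\Big\}.
\end{equation}
Until the end of the proof of Lemma \ref{lem:key} we use only the following properties:
\begin{equation}\label{eq:rhoprop}
\begin{gathered}
\varrho\ge0\text{ is $\tfrac1{10}$-Lipschitz},\qquad \varrho(x)\ge\tfrac1{10}(|x|-2),\\
\text{every }B_r(x)\subset B_{50}\text{ with }r>\varrho(x)/4\text{ is good}.
\end{gathered}
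\end{equation}

Take a dyadic grid of half-open cubes in which the cubes of generation $j\ge0$ have diameter $2^{-j}/10$. For such a cube $Q$, with center $x_Q$, put $r_Q:=2^{-j}$ and $B_Q:=B_{r_Q}(x_Q)$. We call $Q$ light or heavy if $B_Q$ is. Note that $B_{Q'}\subset\frac9{16}B_Q$ for each proper descendant $Q'$ of $Q$.

The \emph{roots} are the cubes of generation $0$ which meet $B_{30}$. Among the roots and their descendants, let
\[
\cT:=\{Q:\ Q\text{ is heavy and }r_Q\ge\varrho(x_Q)\}.
\]
Then $|x_Q|\le12$ for $Q\in\cT$. A \emph{leaf} is a cube outside $\cT$ which is a root or a child of a cube of $\cT$. Let $\cW$ be the set of light leaves which are not roots, and let $\cB$ be the set of all other leaves. The roots with $|x_Q|>12$ belong to $\cB$.

\begin{lemma}\label{lem:tree}
\begin{itemize}
\item[\rm(i)] If $Q\in\cT\cup\cW\cup\cB$, then $B_Q$ is good. If moreover $Q$ is not a root, then its parent belongs to $\cT$ and $\varrho(x_Q)\le3r_Q$.
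\item[\rm(ii)] For $D\ge r$, any ball of radius $D$ contains the centers of at most $C(D/r)^d$ cubes $Q\in\cT\cup\cW$ with $r_Q=r$.
\item[\rm(iii)] The leaves are disjoint and cover $B_{30}$ up to a Lebesgue null set, and $\sum_{Q\in\cB}r_Q^d\le C$.
\item[\rm(iv)] If $Q\in\cT$ and a leaf $Q'$ meets $8B_Q$, then $r_{Q'}\le20r_Q$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The balls of the roots are good by hypothesis. By the Lipschitz bound, the condition $r_Q\ge\varrho(x_Q)$ passes from a cube to its parent and gives $\varrho(x_{Q'})\le3r_{Q'}$ for its children $Q'$. All the corresponding balls are good by \eqref{eq:rhoprop}. The parent of a cube of $\cT$ is heavy by \eqref{eq:light}.

(ii) It is enough to count the cubes of $\cT$. Their balls have bounded overlap and satisfy $\mu(B_Q)\ge\e_0r^d/2$. They lie in a ball of radius $3D$ centered at one of the $x_Q$, which is good if $D\le10$. If $D>10$, we use $\mu(B_{50})\le50^d\Phi_0$.

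(iii) Disjointness follows from (i). By (ii), the cubes of generation $j$ in $\cT$ have total volume $O(2^{-2mj})$, which gives the covering property. If $Q\in\cB$ is not a root, then $Q$ is heavy and $r_Q<\varrho(x_Q)\le3r_Q$. Hence $\frac9{10}r_Q\le\varrho\le4r_Q$ on $B_Q$. So these balls have bounded overlap, and each has measure at least $\e_0r_Q^d/2$.

(iv) Otherwise $B_Q\subset\frac12B_{Q'}$. If $Q'$ is light, then so is $Q$ by \eqref{eq:light}. If $Q'$ is heavy, then $\varrho(x_{Q'})>r_{Q'}$ and hence $\varrho(x_Q)>r_Q$. Both contradict $Q\in\cT$.
\end{proof}

The quantity to be estimated is
\[
S:=\sum_{Q\in\cT\cup\cW}r_Q^d\,w(Q),\qquad\text{where}\quad
w(Q):=\begin{cases}H(8B_Q)&\text{if }Q\in\cT,\\ \E(\frac12B_Q)&\text{if }Q\in\cW,\\ \sqrt\delta&\text{if }Q\in\cB.\end{cases}
\]
In all three cases $w(Q)\le C\sqrt\delta$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:leaf}
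\int_Qg_l\,dx\le Cr_Q^{d+l}w(Q)\qquad\text{for every leaf }Q.
\end{equation}
For $Q\in\cT$ let $L_Q$ be a plane realizing $H(8B_Q)$. We put
\begin{align*}
t(Q)&:=r_Q^{-d}\int_{2B_Q}A:P_{L_Q}\,dx+\sum_{l=1}^{m-1}r_Q^{-d-l}\int_{8B_Q}g_l\,dx&&(Q\in\cT),\\
b(Q)&:=r_Q^{-d}\min_L\int_QA:P_L\,dx&&(Q\in\cW).
\end{align*}

\begin{lemma}\label{lem:tilt}
For every integer $J\ge1$,
\[
\sum_{Q\in\cT}r_Q^d\,t(Q)\le C(S+\sqrt\delta),\qquad\sum_{Q\in\cW}r_Q^d\,b(Q)\le C\Big(\frac SJ+J\sqrt\delta\Big).
\]
\end{lemma}

\begin{proof}
Let $Q\in\cT$. Since $\Phi(B_Q)\ge\e_0/2$ and $H(8B_Q)\le\delta$, the plane $L_Q$ contains a point $x_0\in2B_Q$. Use coordinates adapted to $L_Q$ with origin $x_0$. Let $\zeta$ be a radial cutoff function which equals $1$ on $B_{4r_Q}(x_0)\supset2B_Q$ and is supported in $B_{5r_Q}(x_0)\subset8B_Q$. From \eqref{eq:poh}, Lemma \ref{lem:plane}(i), \eqref{eq:leaf} and Lemma \ref{lem:tree}(iii),(iv), we obtain
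\[
t(Q)\le Cw(Q)+C\sum_{Q'\text{ leaf},\ Q'\cap8B_Q\ne\emptyset}\Big(\frac{r_{Q'}}{r_Q}\Big)^{d+1}w(Q').
\]
A given leaf $Q'$ occurs here for a bounded number of cubes $Q$ of each generation, and only when $r_Q\ge r_{Q'}/20$. Multiplying by $r_Q^d$ and summing proves the first inequality.

A cube of $\cW$ of generation $j$ has $j$ ancestors in $\cT$, and the cubes of $\cW$ are disjoint. Therefore the cubes of generation greater than $J$ contribute at most $J^{-1}\sum_{\cT}r_Q^dt(Q)$ to the second sum. Each of the remaining generations contributes at most $C\sqrt\delta$, by $b\le Cw$ and Lemma \ref{lem:tree}(ii).
\end{proof}

\subsection{The blow-up argument}\label{section:3.3}

\begin{lemma}\label{lem:key}
There are $\delta_0>0$ and $C>0$ such that $S\le C\sqrt\delta$ whenever $\delta\le\delta_0$.
\end{lemma}

\begin{proof}
Replacing $\varrho$ by $\max\{\varrho,\varrho_0\}$ with $\varrho_0>0$ preserves \eqref{eq:rhoprop} and makes $\cT$ finite. As $\varrho_0\searrow0$, the new families $\cT$ and $\cW$ increase to the original ones. So it suffices to prove the estimate for all functions $\varrho$ which satisfy \eqref{eq:rhoprop} and for which $\cT$ is finite. If this fails, there are functions $u_k$, numbers $\delta_k\to0$ and corresponding decompositions with
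\[
S_k<\infty,\qquad S_k/\sqrt{\delta_k}\to\infty.
\]
We omit the index $k$ from $\cT,\cW,\cB,w,b,\varrho$ and $L_Q$, and we pass to subsequences without further mention. The argument has five steps.

\medskip\noindent
\textbf{Step 1:} \textsl{Selection of a cube.}

Let $\beta:=0$ on $\cT$, $\beta:=b$ on $\cW$ and $\beta:=\sqrt{\delta_k}$ on $\cB$. By Lemmata \ref{lem:tree}(iii) and \ref{lem:tilt},
\[
0<\eta_k:=S_k^{-1}\sum_Qr_Q^d\,\beta(Q)\to0.
\]
For two cubes put
\[
\kappa(Q,Q'):=\frac{r_Q^{1/2}\,r_{Q'}^{d+1/2}}{D^{d+1}},\qquad D:=r_Q+r_{Q'}+|x_Q-x_{Q'}|.
\]
Fix $Q'$. By Lemma \ref{lem:tree}(ii), for $i,j\ge0$ there are at most $C2^{jd}$ cubes $Q\in\cT\cup\cW$ with $D\simeq2^ir_{Q'}$ and $r_Q\simeq2^{-j}D$. Hence
\[
\sum_{Q\in\cT\cup\cW}r_Q^d\,\kappa(Q,Q')=r_{Q'}^d\sum_{Q\in\cT\cup\cW}\Big(\frac{r_Q}{D}\Big)^{d+1/2}\Big(\frac{r_{Q'}}{D}\Big)^{1/2}\le Cr_{Q'}^d.
\]
It follows that the positive function
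\[
w^*(Q):=\sum_{Q'\in\cT\cup\cW\cup\cB}\kappa(Q,Q')\big(w(Q')+\eta_k^{-1}\beta(Q')\big)
\]
satisfies $\sum_{\cT\cup\cW}r_Q^dw^*(Q)\le CS_k$. By the definition of $S_k$, there is a cube $Q_k\in\cT\cup\cW$ with
\[
w^*(Q_k)\le Cw_k,\qquad\text{where}\quad 0<w_k:=w(Q_k)\le C\sqrt{\delta_k}.
\]
In particular,
\begin{equation}\label{eq:far}
\kappa(Q_k,Q')\le C\eta_k\qquad\text{for all }Q'\in\cB.
\end{equation}
Taking a root for $Q'$, we see that $r_{Q_k}\to0$.

We now translate and dilate so that $x_{Q_k}=0$ and $r_{Q_k}=1$, keeping the same notation. The rescaled domains exhaust $\R^N$, and
\begin{equation}\label{eq:sel}
\sum_{Q\in\cT\cup\cW\cup\cB}\frac{r_Q^{d+1/2}}{(1+r_Q+|x_Q|)^{d+1}}\big(w(Q)+\eta_k^{-1}\beta(Q)\big)\le Cw_k.
\end{equation}
There are only finitely many possibilities for the grid of any given size. By a diagonal argument we may assume that, for large $k$, the grid of each size is independent of $k$, and so is the membership of each fixed cube in $\cT$, $\cW$ and $\cB$. By \eqref{eq:far}, no fixed cube belongs to $\cB$.

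\medskip\noindent
\textbf{Step 2:} \textsl{There are a plane $L$ and $\theta>0$ such that}
\begin{equation}\label{eq:flat}
\mu_k\rightharpoonup\mu_\infty:=\theta\,\Hd\res L,\qquad A(u_k):P_L\to0\ \text{ in }L^1_\loc.
\end{equation}
\textsl{Every fixed cube with $\frac12B_Q\cap L\neq\emptyset$ belongs to $\cT$, and every $x\notin L$ lies in a fixed cube $Q\in\cW$ with $r_Q/2\le\dist(x,L)\le3r_Q$.}

Since $\varrho(0)\le3$, each ball $B_R$ with $R\ge1$ is good for large $k$. So $(u_k)$ has a limit in which the function is constant. The support of the measure $\mu_\infty$ in each $B_R$ lies in a plane, and hence $\supp\mu_\infty$ lies in a single plane $L$. Also $\mu_\infty(\overline{B_3})>0$, because $Q_k$ or its parent is heavy. Lemma \ref{lem:plane}(iii) now gives \eqref{eq:flat}.

Let $Q$ be a fixed cube. For large $k$, it is light if $\overline{B_Q}\cap L=\emptyset$, and by \eqref{eq:R} it is heavy if $\frac34B_Q\cap L\ne\emptyset$. A sufficiently large fixed ancestor $Q'$ of $Q$ is therefore heavy, and it satisfies $\varrho(x_{Q'})\le3+|x_{Q'}|/10\le r_{Q'}$. Thus $Q'\in\cT$. Consequently, if $Q\notin\cT$, then $Q$ is contained in a fixed leaf. This leaf belongs to $\cW$, so $Q$ is light by \eqref{eq:light}. This proves the assertion about $\cT$.

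A small cube containing a given $x\notin L$ is light, and so it is contained in a fixed leaf $Q\in\cW$. The ball $\frac34B_Q$ misses $L$, while the closed ball of the parent of $Q$ meets $L$. This gives the bounds for $\dist(x,L)$.

\medskip\noindent
\textbf{Step 3:} \textsl{For suitable constants $c_k$, the functions $w_k^{-1/2}(u_k-c_k)$ converge in $C^\infty_\loc(\R^N\setminus L)$ to a solution $v$ of $\Delta^mv=0$ satisfying {\rm(a)} and {\rm(b)} of Lemma \ref{lem:liouville}. Moreover, with $T_\rho:=\{\dist(\cdot,L)<\rho\}$,}
\begin{equation}\label{eq:rem}
\limsup_{k\to\infty}\frac1{w_k}\int_{B_R\cap T_\rho}g_l(u_k)\,dx\le C_R\,\rho^{1/2}\qquad(0<\rho\le1).
\end{equation}

By Step 2, a compact subset of $\R^N\setminus L$ is covered by finitely many fixed cubes of $\cW$, and each of them has $w(Q)=O(w_k)$ by \eqref{eq:sel}. Applying \eqref{eq:R} to the balls $\frac12B_Q$, we get $D^ju_k=O(w_k^{1/2})$ for $j\ge1$ and $\Delta^mu_k=O(w_k)$ on the compact set. This gives the convergence and the equation.

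The cubes of $\cW$ which meet the region in (a) have $r_Q\simeq\rho$ and $|x_Q|\le CR$. Thus (a) follows from $\int_Q|\nabla u_k|^2dx\le Cr_Q^{N-2}w(Q)$ and \eqref{eq:sel}. For a fixed $Q\in\cW$, \eqref{eq:sel} also shows that $b(Q)/w_k\to0$. Hence (b) holds in the interior of $Q$, with $V$ a limit of the minimizing directions.

By Step 2, all cubes with $10\rho\le r_Q<20\rho$ which meet $B_R\cap T_\rho$ belong to $\cT$ for large $k$. So every leaf meeting this set has $r_Q\le10\rho$. Summing \eqref{eq:leaf} over these leaves, and using $r_Q^{d+l}\le C\rho^{1/2}r_Q^{d+1/2}$ and \eqref{eq:sel}, we obtain \eqref{eq:rem}.

\medskip\noindent
\textbf{Step 4:} \textsl{There are planes $L_k\to L$ such that}
\begin{equation}\label{eq:height}
\limsup_{k\to\infty}\frac1{w_k}\int_{B_R\cap T_\rho}\dist(\cdot,L_k)^2\,d\mu_k\le C_R\,\rho^{3/2}\qquad(0<\rho\le1).
\end{equation}

Let $\cT_0\subset\cT$ be the family of fixed cubes with $\frac12B_Q\cap L\ne\emptyset$. By \eqref{eq:sel}, we may assume that $w(Q)/w_k\to w_\infty(Q)<\infty$ for all $Q\in\cT_0$. For such $Q$ we have $L_Q\to L$ by \eqref{eq:flat}.

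Let $Q,Q'\in\cT_0$ with $B_Q\subset8B_{Q'}$. Take $d+1$ small balls in $B_Q$, centered at affinely independent points of $L$. By \eqref{eq:flat} and Chebyshev's inequality, each of them contains a point at distance $O(w_k^{1/2})$ from both $L_Q$ and $L_{Q'}$. So these two planes are $O(w_k^{1/2})$-close on bounded sets. By comparison with a large third cube, the same holds for any two cubes of $\cT_0$.

Fix $Q_0\in\cT_0$ and use coordinates $(y,z)$ adapted to $L_{Q_0}$. They depend on $k$, and we choose them to converge to coordinates adapted to $L$. For $Q\in\cT_0$, the plane $L_Q$ is a graph $z=w_k^{1/2}f_{Q,k}(y)$, where the affine maps $f_{Q,k}$ converge to some $f_Q$. Then
\begin{equation}\label{eq:graph}
\limsup_{k\to\infty}\int_{8B_Q}\big|w_k^{-1/2}z-f_{Q,k}(y)\big|^2d\mu_k\le Cr_Q^{d+2}w_\infty(Q).
\end{equation}
In particular $\int_{B_R}|z|^2d\mu_k=O(w_k)$ for each $R$. By the Cauchy--Schwarz inequality, the measures $w_k^{-1/2}z\,\mu_k$ converge weakly to $f\mu_\infty$ for some $f\in L^2_\loc(L;\R^{2m})$. By lower semicontinuity,
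\begin{equation}\label{eq:graph2}
\int_{8B_Q}|f-f_Q|^2\,d\mu_\infty\le Cr_Q^{d+2}w_\infty(Q)\qquad(Q\in\cT_0).
\end{equation}

We claim that $f$ is harmonic. For $\varphi\in C_c^\infty(\R^d)$, a vector $e$ in the $z$-space and $\chi$ as in Lemma \ref{lem:log}, we use \eqref{eq:poh} for $u_k$ with
\[
X=\chi(z)\big\{\varphi(y)e-(e\cdot z)\nabla\varphi(y)\big\}.
\]
By Step 3, the term $\cR$ and the region $\{|z|\ge1\}$ contribute $O(w_k)$. For $|z|<1$, the symmetric part of $DX$ is $-(e\cdot z)D_y^2\varphi$. Therefore
\[
\Big|\int\chi\,(e\cdot z)\Delta\varphi\,d\mu_k\Big|\le C\int_{\supp X}|z|\,A(u_k):P_{L_{Q_0}}\,dx+O(w_k)=o(w_k^{1/2}),
\]
where we used the Cauchy--Schwarz inequality, $A:P_{L_{Q_0}}\le|D^mu_k|^2$ and \eqref{eq:flat}. Hence $\Delta f=0$.

For large cubes $Q$ containing a given point of $L$, \eqref{eq:sel} gives $w_\infty(Q)\le Cr_Q^{1/2}$. By \eqref{eq:graph2} and interior estimates for the harmonic function $f-f_Q$, we have $|D^2f|\le Cr_Q^{-3/4}$ at that point. So $f$ is affine.

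Let $L_k$ be the graph of $w_k^{1/2}f$. From \eqref{eq:flat}, \eqref{eq:graph} and \eqref{eq:graph2} we get
\[
\limsup_{k\to\infty}\frac1{w_k}\int_Q\dist(\cdot,L_k)^2\,d\mu_k\le Cr_Q^{d+2}w_\infty(Q)\qquad(Q\in\cT_0).
\]
We sum over the finitely many cubes with $10\rho\le r_Q<20\rho$ which meet $B_R\cap T_\rho$, all of which are in $\cT_0$. Then \eqref{eq:sel} gives \eqref{eq:height}.

\medskip\noindent
\textbf{Step 5:} \textsl{Conclusion.}

Now let $(y,z)$ be convergent coordinates adapted to $L_k$. Put $X_k=\zeta(y)^2\chi(z)z$, where $\zeta\in C_c^\infty(\R^d)\setminus\{0\}$ and $0\le\zeta\le1$. For $\rho<1/2$, Lemma \ref{lem:plane}(i), \eqref{eq:rem} and \eqref{eq:height} give the one-sided bound
\[
\limsup_{k\to\infty}\frac1{w_k}\int_{T_\rho}\p(u_k,X_k)\,dx\le C\rho^{1/2}.
\]
The integral over $\R^N$ vanishes by \eqref{eq:poh}, and outside $T_\rho$ we may pass to the limit by Step 3. Thus
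\[
\int_{|z|>\rho}\p(v,\zeta^2\chi z)\,dx\ge-C\rho^{1/2}.
\]
This is condition (c), and Lemma \ref{lem:liouville} shows that $v$ is constant.

If $Q_k\in\cW$, then $\overline{B_{1/2}}\cap L=\emptyset$ by Step 2, and hence $1=\E(u_k;B_{1/2})/w_k\to0$. If $Q_k\in\cT$, then for every $\rho\le1$,
\[
1\le\limsup_{k\to\infty}\frac1{w_k}\int_{B_8}\dist(\cdot,L_k)^2\,d\mu_k\le C\rho^{3/2},
\]
by \eqref{eq:height} and because $\mu_k(B_8\setminus T_\rho)=o(w_k)$. Both cases are impossible, and the lemma is proved.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:neck}]
We use the function $\varrho$ in \eqref{eq:rho}. Let $x\in Q\in\cT$ and $r_Q/2\le r\le r_Q$. For $x'\in B_r(x)\subset2B_Q$ and $\xi=x'-x$, we have at the point $x'$
\[
A\xi\cdot\xi\le2r^2A:P_{L_Q}+4|D^mu|^2\big(\dist(x',L_Q)^2+\dist(x,L_Q)^2\big).
\]
Since $\Phi(2B_Q)\le\Phi_0$, Lemma \ref{lem:mono} yields
\[
|r\,\partial_r\Psi(x,r)|\le C\big(t(Q)+w(Q)+r_Q^{-2}\dist(x,L_Q)^2\big).
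\]
Integrate with respect to $dr/r$ and $d\mu(x)$, and sum over $Q\in\cT$. If $r(x)$ denotes the number $r_{Q'}$ for the leaf $Q'$ containing $x$, then Lemmata \ref{lem:tilt} and \ref{lem:key} give
\begin{equation}\label{eq:var}
\int_{B_1}\int_{r(x)}^1|\partial_r\Psi(x,r)|\,dr\,d\mu(x)\le C\sum_{Q\in\cT}r_Q^d\big(t(Q)+w(Q)\big)\le C\sqrt\delta.
\end{equation}
By Lemma \ref{lem:key}, and by \eqref{eq:light} for the roots, the union of the light leaves has $\mu$-measure at most $C\sqrt\delta$. Let $Z$ consist of the points of $B_1$ which lie in no heavy leaf, or at which the inner integral in \eqref{eq:var} exceeds $\delta^{1/4}$. Then $\mu(Z)\le C\delta^{1/4}$.

A point $x\in B_1\setminus Z$ lies in a heavy leaf, so $\varrho(x)\ge\frac9{10}r(x)$. By \eqref{eq:rho} there is a bad ball $B_r(x')$ with $4r-|x-x'|/10>r(x)/2$. Hence $8s_\delta(x)\ge r(x)>0$, and the proposition follows.
\end{proof}

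\section{The energy identity}\label{section:4}

\subsection{The identity in the class $\cA$}\label{section:4.1}

\begin{proposition}\label{prop:abstract}
Let $u_k\in\cA(\Omega)$ have a limit with defect measure $\nu=\Theta\,\Hd\res\Sigma$. Suppose that the energies of all bubbles of $(u_k)$, if there are any, have a positive lower bound. Then, for $\Hd$-a.e.\ $x\in\Sigma$, the number $\Theta(x)$ is a finite sum of energies of bubbles at $x$. In particular, if there are no bubbles, then $\nu=0$ and $\Hd(\Sigma)=0$.
\end{proposition}

After decreasing $\e_1$, we may assume that all bubbles have energy at least $\e_1$. We call a rescaling at $x$ \emph{flat with density $\Theta>0$} if its limit on $\R^N$ consists of a constant function and the measure $\Theta\,\Hd\res L$, for a plane $L\ni0$. By Lemma \ref{lem:sigma}, such a density is at least $\e_1$.

\begin{lemma}\label{lem:split}
Under the hypothesis of Proposition \ref{prop:abstract}, suppose that there is a flat rescaling at $x$ with density $\Theta$. Then there is a rescaling at $x$ whose limit function and defect measure have the form
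\[
\omega(z)\qquad\text{and}\qquad\sum_{j=1}^q\theta_j\,\Hd\res(\R^d\times\{z_j\}),
\]
with $q\ge0$, distinct points $z_j$ and $\theta_j\ge\e_1$. Moreover, $\Theta=E(\omega)+\sum_j\theta_j$, and either $\omega$ is a bubble at $x$, or $\omega$ is constant and $q\ge2$.
\end{lemma}

\begin{proof}
Denote the flat rescaling by $(u_k)$ again, and let $\Psi_k$ be formed from $\mu_k$. We apply Proposition \ref{prop:neck} with $\Phi_0:=100^d(\alpha_d\Theta+2)$. Choose $\delta_0\ge\delta_1>\delta_2>\cdots$ with
\[
C_*\sum_{i\ge1}\delta_i^{1/4}<\frac{\alpha_d\Theta}2,\qquad2\delta_1^{1/4}<c_\phi\e_1.
\]
For fixed $\delta>0$ and $r_0>0$, all balls in $B_{50}$ of radius at least $r_0$ are good when $k$ is large. So Proposition \ref{prop:neck} applies to $u_k$ with $\delta=\delta_i$ for all $i\le I_k$, where $I_k\to\infty$. Furthermore $\mu_k(B_1)\to\alpha_d\Theta$, and $\int_{B_2}A(u_k):P_L\,dx\to0$ by Lemma \ref{lem:plane}(iii).

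We use the weak type $(1,1)$ inequality for the centered maximal function with respect to $\mu_k$, whose constant depends only on $N$. It allows us to choose $x_k\in B_1$ outside all the exceptional sets for $i\le I_k$, in such a way that $\dist(x_k,L)\to0$ and
\begin{equation}\label{eq:max}
\int_{B_r(x_k)}A(u_k):P_L\,dx\le o(1)\,\mu_k(B_r(x_k))\qquad\text{uniformly in }r\in(0,1].
\end{equation}
Write $s_{i,k}:=s_{\delta_i}(x_k)$. For each fixed $i$ we have $0<s_{1,k}\le s_{i,k}\to0$ and
\begin{equation}\label{eq:const}
|\Psi_k(x_k,r)-c_\phi\Theta|\le\delta_i^{1/4}+o(1)\qquad\text{for }8s_{i,k}\le r\le1.
\end{equation}

The balls $B_r(x_k)$ with $s_{i,k}<r\le1$ are good for $\delta_i$. Hence, along a subsequence which we choose for all $i$ at once, $u_k(x_k+s_{i,k}\,\cdot)$ has a limit $(\omega^i,\mu^i,\bA^i)$ on $\R^N$, and $\Lambda(\omega^i;B_R)\le\delta_i$ for $R\ge1$. By \eqref{eq:max}, $\bA^i:P_L=0$. In coordinates adapted to $L$, it follows that $D^{m-1}\nabla_y\omega^i=0$. So $\nabla_y\omega^i$ is a polynomial, and it vanishes by the bound for $\Lambda$.

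Lemma \ref{lem:plane}(ii) now shows that $\mu^i=dy\otimes\bar\mu^i$ for a measure $\bar\mu^i$ on $\R^{2m}$. The function $\Psi(0,R)$ formed from $\mu^i$ tends to $c_\phi\bar\mu^i(\R^{2m})$ as $R\to\infty$, and to $c_\phi\bar\mu^i(\{0\})$ as $R\to0$. By \eqref{eq:const},
\begin{equation}\label{eq:mass}
c_\phi\,\big|\bar\mu^i(\R^{2m})-\Theta\big|\le\delta_i^{1/4}.
\end{equation}
The concentration set of this limit is the union of the planes over the atoms of $\bar\mu^i$. By Lemma \ref{lem:sigma}, $\bar\mu^i$ is the sum of $|D^m\omega^i|^2dz$ and finitely many atoms of mass at least $\e_1$, and $\omega^i$ is either constant or a bubble at $x$.

We claim that
\begin{equation}\label{eq:nontriv}
\omega^i\text{ is nonconstant, or $\bar\mu^i$ has at least two atoms.}
\end{equation}
Indeed, there is a ball $B=B_r(x')$, bad for $\delta_i$, with $s_{i,k}/2<r\le s_{i,k}$ and $|x'-x_k|\le40r$. By \eqref{eq:const}, $\Phi(B)\le100^d\Psi_k(x_k,100r)\le\Phi_0$ for large $k$. Thus $\Lambda(B)+H(B)>\delta_i$. If \eqref{eq:nontriv} were false, this sum would tend to $0$.

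Suppose that $s_{1,k}/s_{i,k}\to0$ along a subsequence, for some $i$. Then \eqref{eq:const} for the index $1$ gives $c_\phi|\bar\mu^i(\{0\})-\Theta|\le\delta_1^{1/4}$. Together with \eqref{eq:mass}, this yields $\bar\mu^i(\R^{2m}\setminus\{0\})<\e_1$, which contradicts \eqref{eq:nontriv}. So $s_{1,k}/s_{i,k}$ stays away from $0$ for each $i$, and $\bar\mu^i$ is the image of $\bar\mu^1$ under a dilation. Letting $i\to\infty$ in \eqref{eq:mass}, we obtain $\bar\mu^1(\R^{2m})=\Theta$. The rescaling with $i=1$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:abstract}]
By Proposition \ref{prop:rect}, at $\Hd$-a.e.\ $x\in\Sigma$ the measures $r^{-d}\nu(x+r\,\cdot)$ converge to $\Theta(x)\Hd\res L$ for some plane $L\ni0$. By \eqref{eq:zero} and \eqref{eq:camp2}, we also have $\E(u;B_r(x))\to0$ at $\Hd$-a.e.\ $x$. At such a point, a diagonal argument gives a flat rescaling with density $\Theta(x)$.

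We show by induction on the integer part of $\Theta/\e_1$ that the density $\Theta$ of any flat rescaling at $x$ is a finite sum of energies of bubbles at $x$. Apply Lemma \ref{lem:split}. In both alternatives, $\e_1\le\theta_j\le\Theta-\e_1$ for all $j$. If $\Theta<2\e_1$, then $q=0$ and $\Theta=E(\omega)$. In general,
\[
\Phi\big(\omega;B_r((0,z_j))\big)\le\alpha_d\int_{|z-z_j|<r}|D^m\omega|^2\,dz\to0\quad\text{as }r\to0.
\]
So the same diagonal argument at the point $(0,z_j)$ produces a flat rescaling at $x$ with density $\theta_j$, to which the induction hypothesis applies.
\end{proof}

\subsection{A small energy estimate}\label{section:4.2}

\begin{proposition}\label{prop:eps}
There are constants $\e_0,C_0,C_1,\dots$, depending only on $m$, $N$ and $\M$, for which $\cA(\Omega)$ contains every smooth polyharmonic map $\Omega\to\M$ and, if $m=2$, every stationary weakly polyharmonic map $\Omega\to\M$.
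\end{proposition}

\begin{proof}
For smooth $u$ put $G_u:=\sum_{j=1}^{2m-1}|D^ju|^{1/j}$.

\medskip\noindent
\textbf{Step 1:} \textsl{Let $B$ have radius $r$. If $u$ is a smooth polyharmonic map in $\frac78B$ and $rG_u\le16$ there, then \eqref{eq:R} holds with constants depending only on $m,N,\M$.}

We may take $r=1$. Applying $\Delta^{m-1}\diver$ to the identity $(I-\Pi(u))\nabla u=0$ and using \eqref{eq:map}, we see that $\Delta^mu$ is a sum of terms
\[
c(u)\big(D^{j_1}u,\dots,D^{j_q}u\big),\qquad q\ge2,\quad j_i\ge1,\quad j_1+\dots+j_q=2m,
\]
with smooth multilinear coefficients $c$. Hence $u$ solves a linear system $\Delta^mu=\sum_{j=1}^{2m-1}a_jD^ju$ with bounded coefficients. Interior $L^p$ estimates, followed by Schauder estimates, give $|D^ju|\le C_j\|\nabla u\|_{L^2(\frac78B)}$ in $\frac34B$. Each term above has at least two factors and $\|\nabla u\|_{L^2(\frac78B)}\le C$, so the quadratic bound for $\Delta^mu$ follows.

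\medskip\noindent
\textbf{Step 2:} \textsl{There is $\e_2>0$ such that $rG_u(x)<1$ whenever $u$ is a smooth polyharmonic map near $\overline{B_r(x)}$ and $\E(B_r(x))\le\e_2$.}

Otherwise there are smooth polyharmonic maps $u_k$ near $\overline{B_1}$ with $G_{u_k}(0)\ge1$ and $\E(u_k;B_1)\to0$. Put
\[
\lambda_k:=\min\big\{\E(u_k;B_r(x)):\ B_r(x)\subset B_1,\ rG_{u_k}(x)\ge1\big\}.
\]
Since $G_{u_k}$ is bounded and continuous on $\overline{B_1}$, the admissible pairs $(x,r)$ form a nonempty compact set. Also $u_k$ is nonconstant on each admissible ball. Thus the minimum is attained, and $0<\lambda_k\to0$. After rescaling, we may assume that it is attained by $B_1$.

Let $v_k:=\lambda_k^{-1/2}u_k$. These functions are stationary and $\E(v_k;B_1)=1$. Suppose that a ball $B\subset B_1$ of radius $r$ satisfies $\E(v_k;B)\le8^{-N}$. For $x\in\frac78B$ we then have $\E(u_k;B_{r/8}(x))<\lambda_k$, and hence $rG_{u_k}(x)<8$ by minimality. Step 1 gives
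\begin{equation}\label{eq:lin}
r^j|D^jv_k|\le C_j\,\E(v_k;B)^{1/2},\qquad r^{2m}|\Delta^mv_k|\le C_0\lambda_k^{1/2}\,\E(v_k;B)\qquad\text{in }\tfrac34B.
\end{equation}
So $v_k\in\cA(B_1)$, with constants independent of $k$. Pass to a limit, with function $v$, defect measure $\nu$ and concentration set $\Sigma$.

By \eqref{eq:lin}, a bubble $\omega$ of $(v_k)$ would satisfy $\Delta^m\omega=0$ outside a finite set. No nonzero element of $H^{-m}_\loc(\R^{2m})$ has finite support, so $\Delta^m\omega=0$ in $\R^{2m}$. The growth condition in Definition \ref{def:bubble} and interior estimates then give $\nabla\omega=0$. Hence there are no bubbles, and Proposition \ref{prop:abstract} yields $\nu=0$ and $\Hd(\Sigma)=0$.

By \eqref{eq:lin} again, $\Delta^mv=0$ in $B_1\setminus\Sigma$. For a compact set $F$ with $\mathcal H^{N-2m}(F)=0$, there are $\zeta_i\in C_c^\infty(\R^N)$, equal to $1$ near $F$, with $\zeta_i\to0$ in $H^m$ (Harvey and Polking \cite[Lemma 3.2]{HP}). Given $\varphi\in C_c^\infty(B_1)$, take $F=\Sigma\cap\supp\varphi$ and test the equation with $(1-\zeta_i)\varphi$. In the limit we get $\Delta^mv=0$ in $B_1$. So $v$ is smooth and, as $\nu=0$, the set $\Sigma$ is empty. By Lemma \ref{lem:sigma}, $D^ju_k(0)=O(\lambda_k^{1/2})$ for all $j\ge1$. This contradicts $G_{u_k}(0)\ge1$.

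\medskip\noindent
\textbf{Step 3:} \textsl{Conclusion.}

Let $B\subset\Omega$ have radius $r$ and let $\E(B)\le\e_0$. We first note that $u$ is smooth in $\frac{15}{16}B$ if $\e_0$ is small. This needs a proof only in the stationary case with $m=2$. There we use the theorem of Wang \cite{Wa} and Struwe \cite{St}: there is $\e(N,\M)>0$ such that a stationary biharmonic map with
\[
\rho^{4-N}\int_{B_\rho(x)}\big(|D^2u|^2+|\nabla u|^4\big)\,dx<\e(N,\M)
\]
is smooth near $x$. Since $u$ is bounded, the Gagliardo--Nirenberg inequality bounds the left-hand side by $C\E(B_\rho(x))$. We apply this with $\rho=r/16$ at every $x\in\frac{15}{16}B$.

If also $\e_0\le16^{-N}\e_2$, then Step 2 for the balls $B_{r/16}(x)$ with $x\in\frac78B$ gives $rG_u\le16$ in $\frac78B$. Step 1 completes the proof.
\end{proof}

\subsection{Proof of the main theorem}\label{section:4.3}

\begin{proof}[Proof of Theorem \ref{thm:main}]
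By Proposition \ref{prop:eps}, $u_k\in\cA(\Omega)$. Assertions (i) and (ii) follow from Lemma \ref{lem:sigma} and Proposition \ref{prop:rect}.

Let $\omega$ be a bubble of $(u_k)$. It belongs to $H^m_\loc(\R^{2m};\M)$ and is a smooth polyharmonic map outside a finite set $\{z_i\}$. With $\chi$ as in Lemma \ref{lem:log}, the functions $\chi_\rho:=\sum_i\chi((\cdot-z_i)/\rho)$ are bounded in the algebra $H^m\cap L^\infty(\R^{2m})$ and tend to $0$ a.e.\ as $\rho\to0$. For every test function $\varphi$, the maps $(1-\chi_\rho)\Pi(\omega)\varphi$ therefore converge weakly in $H^m$ to $\Pi(\omega)\varphi$. So $\omega$ is weakly polyharmonic on $\R^{2m}$. By \cite{GS}, weakly polyharmonic maps from domains of $\R^{2m}$ into $\M$ are smooth. Hence $\omega$ is smooth.

Regard $\omega$ as a smooth polyharmonic map on $\R^N$ which does not depend on $y$. Then $\Phi(B_R)\le\alpha_dE(\omega)$ for all $R$. Since $\omega$ is bounded, interpolation gives $\Lambda(B_R)\le C(1+E(\omega))$. By \eqref{eq:camp},
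\[
\E(B_R)\le C\theta^2+C_\theta E(\omega)\qquad\text{for all }R>0\text{ and }\theta\in(0,1).
\]
If $E(\omega)$ is smaller than a constant depending only on $m,N,\M$, then $\E(B_R)\le\e_0$ for all $R$. Proposition \ref{prop:eps} then gives $|\nabla\omega|\le C/R$ in $B_{3R/4}$, so $\omega$ is constant, which is excluded. Thus the energies of the bubbles have a positive lower bound, and Proposition \ref{prop:abstract} gives (iii).
\end{proof}

\end{document}
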